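\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\A}{{\mathcal A}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\tL}{\widetilde L}
\newcommand{\db}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A Riemann--Roch theorem in type III]{Harmonic currents, KMS weights and a Riemann--Roch theorem in type III}
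\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\centerline{Abstract}
A harmonic current on a lamination by complex manifolds determines a KMS weight on the algebra of the lamination. This algebra may be of type III, and the leafwise Dolbeault operator does not in general commute with the modular group. We prove that the weight nevertheless acts as a dimension on $L^2$ Dolbeault cohomology. The dimensions are finite and independent of all metrics, they satisfy the holomorphic Morse inequalities, and for K\"ahler leaves they satisfy the Hirzebruch--Riemann--Roch formula. Thus the holomorphic case of Connes' index theorem for measured foliations holds without an invariant transverse measure. The result applies to every compact Riemann surface lamination, and for line bundles on these we determine the dimensions exactly. The proofs use a cyclic one-cocycle obtained by completing the Hochschild coboundary of the weight holomorphically.

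\section{Introduction}

\subsection{Background}
The real valued index theorems of Atiyah \cite{At} and Connes \cite{C1} measure a space of $L^2$ solutions by means of a trace. For a foliation the trace comes from a holonomy invariant transverse measure, and many familiar foliations have none. Their von Neumann algebras are often factors of type III, in which all nonzero projections are equivalent. The index still exists as a $K$-theory class \cite{CS} and can be paired with higher cyclic cocycles \cite{C2}, but the numbers so obtained are no longer differences of dimensions. The purpose of this paper is to prove an index theorem in type III in which they are.

We start from the proposal of Carey, Neshveyev, Nest and Rennie \cite{CNNR} to let a KMS weight take the place of the trace. For a weight with periodic modular group they obtain a real valued index and compute it by a twisted cyclic cocycle with an eta correction; see \cite{Ka} for further developments. Their operator commutes with the modular group, so all dimensions are taken in the centraliser of the weight, where it is a trace. The leafwise elliptic operators of a foliation do not have this property, and the modular group need not be periodic. The twisted spectral triples of \cite{CM} address a different question, since their index is the integer valued one of ordinary $K$-homology.

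Foliation theory offers a natural choice of weight. Garnett \cite{Ga} showed that harmonic measures always exist in the compact case. When the leaves are Riemann surfaces these are the same as positive $\partial\db$-closed currents directed by the leaves \cite{Ca2,BS}. Ghys \cite{Gh1} and Candel \cite{Ca1} used them to define an Euler characteristic, and related its sign to the conformal type of the leaves. Degrees of line bundles are defined in the same way. So the geometric side of the Riemann--Roch formula makes sense on every compact Riemann surface lamination. The formula itself, which is due to Connes (see the survey \cite{Gh2}), requires the current to be closed. As far as we know, no analytic side has been available for the other harmonic currents.

\subsection{Summary of results}
Let $X$ be a compact space laminated by complex manifolds of dimension $n$. A \emph{harmonic current} $T$ is given in each flow box by integration over the plaques against a transverse measure and a positive density $h$ which is pluriharmonic along the plaques. It is closed exactly when $h$ is constant along the plaques, that is, when it is an invariant transverse measure.

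Choose a leafwise Hermitian metric and put $\mu=T\wedge\vol$. On equivariant families of smoothing operators on the universal covers of the leaves we have the weight
$$
\phi(a)=\int_X\tr a(x,x)\,d\mu(x).
$$
It satisfies the KMS condition for the group $a\mapsto h^{it}ah^{-it}$. For a Hermitian holomorphic vector bundle $E$, let $P^q$ be the family of projections onto the $L^2$ harmonic $E$-valued $(0,q)$-forms, and set
$$
\dim_TH^q(E)=\phi(P^q).
$$
For $q=0$ this is the mean value of the Bergman density.

Since $\phi$ is not a trace, neither of the two usual arguments applies. Equivalent projections need not have the same weight, so $\phi(P^q)$ might depend on the metrics. Also the McKean--Singer argument leaves a correction term, which plays the role of the eta term in \cite{CNNR}.

Both difficulties are overcome by writing $h=\re f$ on the universal cover of a leaf, with $f$ holomorphic. Although $f$ is well defined only up to the $ax+b$ group, the commutator with $f$ gives a well defined cyclic one-cocycle $\psi$. Its real part measures the failure of $\phi$ to be a trace. The operator $\db$ commutes with $f$, and we deduce in Section 3 that the correction term vanishes in each degree separately. In Section 4 we apply this to the mapping cone of a change of metrics to obtain invariance of the dimensions.

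Several ingredients have well known precedents. The continuation of $h$ to the universal cover is standard, see \cite{Ga,Mat}. The role of $\partial\db$ in holomorphic index theory is familiar from \cite{BGS}, and mapping cones with a small parameter occur in proofs of homotopy invariance of the signature such as \cite{HS}. The local heat kernel asymptotics which we use are quoted from the literature.

\subsection{The theorems}
Let $X$, $T$ and $E$ be as above. The text also covers noncompact laminations of bounded geometry and finite mass, and so includes singular holomorphic foliations.

\begin{thm}\label{A}
The numbers $\dim_TH^q(E)$ are finite and do not depend on the metric on the leaves or on the metric on $E$. We have $\dim_TH^q(E)=0$ if and only if the reduced $L^2$ Dolbeault cohomology of $E$ in degree $q$ vanishes on the universal cover of almost every leaf.
\end{thm}

\begin{thm}\label{B}
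If the metric on the leaves is K\"ahler, then
$$
\sum_{q=0}^n(-1)^q\dim_TH^q(E)=\big\la T,\Td(TL)\,\ch(E)\big\ra ,
$$
where $TL$ is the holomorphic tangent bundle of the leaves and the right hand side is computed with the Chern connections.
\end{thm}

Without the K\"ahler assumption we prove Demailly's Morse inequalities (Theorem \ref{morse}). The hypothesis on $T$ cannot be weakened: the harmonic currents are the only positive directed currents for which the right hand side is independent of the metrics (Proposition \ref{converse}).

When $n=1$, every metric is K\"ahler and ergodic harmonic currents always exist. Put $\deg_TE=\la T,c_1(E)\ra$ and $\chi(T)=\la T,c_1(TL)\ra$.

\begin{thm}\label{C}
For every compact Riemann surface lamination, every harmonic current $T$ on it and every holomorphic vector bundle $E$,
$$
\dim_TH^0(E)-\dim_TH^1(E)=\deg_TE+\tfrac12\rank(E)\,\chi(T).
$$
If $T$ is ergodic and $E$ is a line bundle, then
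$$
\dim_TH^0(E)=\max\big\{0,\ \deg_TE+\tfrac12\chi(T)\big\}.
$$
In particular, $E$ then has nonzero $L^2$ holomorphic sections on the universal cover of almost every leaf if and only if $\deg_TE>-\frac12\chi(T)$.
\end{thm}

This index is not a pairing with $K$-theory. In Section 6 we give a continuous family of operators in a III$_1$ factor along which it takes every real value. We also compute the dimensions for generic holomorphic foliations of the projective plane.

We point out the limits of these results. We work on the universal covers of the leaves, where $f$ is single valued, and make no claim about other covers. We do not prove Theorem \ref{B} for non-K\"ahler leaves. Finally, for $n\ge2$ a compact lamination need not carry a harmonic current \cite{FSW}.

\section{The construction of a KMS weight from a harmonic current}

\subsection{Laminations and harmonic currents}
Let $X$ be a second countable locally compact Hausdorff space. A lamination of $X$ by complex $n$-manifolds is an atlas of flow boxes $B\times Z$, with $B$ a ball in $\C^n$, whose changes of coordinates are continuous, locally of the form $(w,z)\mapsto(w'(w,z),z'(z))$, and holomorphic in $w$. A vector bundle on $X$ is holomorphic if its transition functions are continuous and holomorphic along the leaves. Metrics, forms and differential operators are always leafwise. They are Borel on $X$ and smooth on each leaf, and when $X$ is compact we require all their leafwise derivatives to be continuous.

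Fix a Hermitian metric on the leaves, with volume form $\vol$. On the universal cover $\tL$ of a leaf we write $dy$ for the volume and $\rho$ for the distance.

We assume throughout that our data have {\bf bounded geometry}, in the following sense. Each point of each $\tL$ is the centre of a holomorphic chart onto the unit ball, which carries frames for the bundles under consideration, holomorphic if the bundle is. In these charts and frames the metrics, their inverses and the coefficients of the operators are bounded, together with each of their derivatives, by constants independent of the point and of the leaf. This is automatic for compact $X$. It implies that the covers $\tL$ are complete and that the volume of their balls grows at most exponentially, uniformly in the centre.

\begin{defn}
A harmonic current $T$ is given by a nonzero measure $\mu$ on $X$ which in each flow box has the form
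$$
d\mu=h(w,z)\,\vol(w)\,d\nu(z),
$$
where $\nu$ is a measure on $Z$, $h$ is Borel, and $h(\cdot,z)$ is strictly positive and pluriharmonic. For a bounded Borel function $u$ we put $\la T,u\vol\ra=\int u\,d\mu$. We call $T$ ergodic if every Borel union of leaves is null or conull.
\end{defn}

The functional $T$ is determined by $h$ and $\nu$, and a change of metric changes only $\mu$. These functionals are exactly the positive directed currents with $\partial\db T=0$, see \cite{Ga,Ca2,BS}. From now on we fix a harmonic current with $\mu(X)<\infty$. When $T$ is paired with a form of mixed degree, only the component of bidegree $(n,n)$ counts.

\subsection{The modular cocycle and its holomorphic completion}
Let $G$ be the groupoid of leafwise homotopy classes of paths. We write its elements as pairs $(x,y)\in\tL\times\tL$ modulo deck transformations. For a function $k$ on $G$, the integral $\int_{\tL}k(x,y)\,dy$ depends only on the image of $x$ in $X$, which we again denote by $x$. We abbreviate $\int_X\int_{\tL}$ to $\iint$.

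The next Lemma is standard, and we include the proof to fix conventions.

\begin{lemma}\label{transport}
After a null set of leaves is discarded, each $\tL$ carries a positive pluriharmonic function $h$, unique up to a constant factor, which is locally proportional to the densities in the flow boxes. The function $\Delta(x,y)=h(y)/h(x)$ is Borel on $G$. For every Borel function $k$ on $G$ which is nonnegative or integrable,
\begin{equation}\label{mt}
\iint k(x,y)\,dy\,d\mu(x)=\iint k(y,x)\,\Delta(x,y)\,dy\,d\mu(x).
\end{equation}
\end{lemma}

\begin{proof}
Where two flow boxes overlap we have two disintegrations of $\mu$. Hence the holonomy carries $\nu$ to a measure equivalent to $\nu'$, and on almost every plaque $h'/h$ is locally constant, equal to the Radon--Nikodym derivative $d\nu/d\nu'$. Take a countable atlas. The leaves containing an exceptional plaque form a null set, since the holonomy pseudogroup is countably generated and preserves null sets. On the other leaves the forms $d\log h$ patch together to a closed one-form $\theta$. Then $\Delta(x,y)=\exp\int_x^y\theta$, which gives the first two statements.

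The groupoid $G$ is covered by countably many sets $B\times B'\times Z_0$, each consisting of the paths which follow a fixed chain of flow boxes. Let $\nu$ be the transverse measure of the first box and $h$ its density, continued along the chain. On such a set the measure $dy\,d\mu(x)$ is $h(x)\,dx\,dy\,d\nu$, and the measure $dx\,d\mu(y)$ is $h(y)\,dx\,dy\,d\nu$. This is \eqref{mt}.
\end{proof}

As $\tL$ is simply connected, $h=\re f$ for a holomorphic function $f$ on $\tL$. Define
$$
c(x,y)=\frac{f(y)-f(x)}{h(x)}.
$$
The only freedom is to replace $f$ by $\lambda f+ib$ with $\lambda>0$ and $b\in\R$, and this does not change $c$. So $c$ is a function on $G$. It is Borel because $c(x,y)=2\int_x^y\Delta(x,\cdot)\,\theta^{1,0}$.

\begin{lemma}\label{cocycle}
The function $c(x,\cdot)$ is holomorphic on $\tL$, and
\begin{gather}
\re c(x,y)=\Delta(x,y)-1,\label{c1}\\
c(x,z)=c(x,y)+\Delta(x,y)\,c(y,z),\qquad \Delta(x,y)\,c(y,x)=-c(x,y).\label{c2}
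\end{gather}
There is a constant $C$ such that $\Delta(x,y)+|c(x,y)|\le Ce^{C\rho(x,y)}$.
\end{lemma}

\begin{proof}
The identities follow from the definition. In each of our charts $h$ is a positive harmonic function on the unit ball, so $\theta=d\log h$ is uniformly bounded by Harnack's inequality. The estimate follows by integrating along a geodesic in the formulas for $\Delta$ and $c$.
\end{proof}

\subsection{The weight and a cyclic cocycle}
Let $\E$ be a Hermitian bundle. Denote by $\A$ the space of Borel kernels $a(x,y)\in\operatorname{Hom}(\E_y,\E_x)$ on $G$ which are smooth on each $\tL\times\tL$ and all of whose derivatives are $O(e^{-N\rho(x,y)})$ for every $N$, uniformly on $G$. These kernels act on the spaces $L^2(\tL,\E)$ and form a $*$-algebra. It is stable under composition on either side with differential operators of bounded geometry. By Lemma \ref{cocycle} all the integrals below converge absolutely.

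\begin{defn}
For $a,a_0,a_1\in\A$ put
$$
\phi(a)=\int_X\tr a(x,x)\,d\mu(x),\qquad
\psi(a_0,a_1)=\iint\tr\big(a_0(x,y)a_1(y,x)\big)\,c(x,y)\,dy\,d\mu(x).
$$
\end{defn}

The functional $\phi$ is positive, and \eqref{mt} gives
\begin{equation}\label{kms}
\phi(a_1a_0)=\iint\tr\big(a_0(x,y)a_1(y,x)\big)\,\Delta(x,y)\,dy\,d\mu(x)=\phi(a_0\,ha_1h^{-1}).
\end{equation}
This is the KMS condition for the group $a\mapsto h^{it}ah^{-it}$. In fact $\phi$ is the restriction of the canonical weight on the von Neumann algebra of the measured groupoid \cite{C1}, though we need only the formulas above.

\begin{prop}\label{psi}
For $a,a_0,a_1,a_2\in\A$ we have:

\noindent (i) $\psi(a_0,a_1)=-\psi(a_1,a_0)$;

\noindent (ii) $\psi(a_0a_1,a_2)-\psi(a_0,a_1a_2)+\psi(a_2a_0,a_1)=0$;

\noindent (iii) $\re\psi(a^*,a)=\phi(aa^*)-\phi(a^*a)$;

\noindent (iv) if $\delta$ is a differential operator of bounded geometry which commutes with multiplication by local holomorphic functions, then
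$$
\psi(a_0\delta,a_1)=\psi(a_0,\delta a_1),\qquad \psi(\delta a_0,a_1)=\psi(a_0,a_1\delta).
$$
\end{prop}

\begin{proof}
(i) Apply \eqref{mt} to the integral defining $\psi(a_1,a_0)$ and use the second identity in \eqref{c2}.

(ii) Let $k(x,y,z)=\tr\big(a_0(x,y)a_1(y,z)a_2(z,x)\big)$. By the first identity in \eqref{c2},
\begin{align*}
\psi(a_0a_1,a_2)-\psi(a_0,a_1a_2)
&=\iint\Big(\int_{\tL}k(x,y,z)\big(c(x,z)-c(x,y)\big)\,dz\Big)dy\,d\mu(x)\\
&=\iint\Big(\int_{\tL}k(x,y,z)\,c(y,z)\,dz\Big)\Delta(x,y)\,dy\,d\mu(x).
\end{align*}
By \eqref{mt} the last expression is
$$
\iint\Big(\int_{\tL}k(y,x,z)\,c(x,z)\,dz\Big)dy\,d\mu(x)=\psi(a_1,a_2a_0).
$$
Now use (i).

(iii) The function $\tr\big(a^*(x,y)a(y,x)\big)$ is real. So the claim follows from \eqref{c1} and \eqref{kms}.

(iv) Fix $x$ and let $M$ be the operator of multiplication by the holomorphic function $c(x,\cdot)$ on $\tL$. The inner integral in $\psi(a_0\delta,a_1)$ is $\tr(a_0\delta Ma_1)(x,x)$, and the one in $\psi(a_0,\delta a_1)$ is $\tr(a_0M\delta a_1)(x,x)$. The integration by parts implicit here is justified by the decay of the kernels, since $c(x,\cdot)$ and its derivatives grow at most exponentially. As $\delta M=M\delta$, the first identity follows. The second is a consequence of the first and (i).
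\end{proof}

Parts (i) and (ii) say that $\psi$ is a cyclic one-cocycle. By \eqref{c1} and \eqref{kms}, replacing $c$ by its real part in the definition of $\psi$ gives $\phi(a_1a_0)-\phi(a_0a_1)$. It is the imaginary part of $c$ which makes (iv) true.

\section{The analytic index from the heat equation}

\subsection{Holomorphic elliptic complexes}
Even for our results on the Dolbeault complex we need a somewhat larger class of complexes.

\begin{defn}
A holomorphic elliptic complex consists of Hermitian bundles $\E^0,\dots,\E^N$ and first order differential operators $\delta\colon\E^q\to\E^{q+1}$, of bounded geometry, such that $\delta^2=0$, $\delta$ commutes with multiplication by local holomorphic functions, and $D=\delta+\delta^*$ is uniformly elliptic. We put $\E=\bigoplus_q\E^q$ and $\Box=D^2$.
\end{defn}

The main example is $\E^q=\Lambda^{0,q}\otimes E$ with $\delta=\db$. We use the following standard facts, which hold for any formally self-adjoint, uniformly elliptic first order operator $D$ of bounded geometry.

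(H1) On each $\tL$ the operator $D$ and its powers are essentially self-adjoint on compactly supported smooth sections \cite{Ch}.

(H2) The operator $e^{-tD^2}$ has a smooth kernel $S_t$. For $t$ in a compact subset of $(0,\infty)$, each derivative of $S_t(x,y)$ in $t,x,y$ is bounded by $Ce^{-\rho(x,y)^2/C}$. Here $C$ depends only on the compact set, the order of the derivative, and the bounded geometry and ellipticity constants. This follows from finite propagation speed and local elliptic estimates \cite{CGT,Roe}.

(H3) The operators $D$ on the covers $\tL$ form a measurable field, hence so do their heat operators, and $S_t$ is Borel on $G$; see \cite{C1,MS}.

Thus $S_t\in\A$. We write $S^q_t$ for its component in degree $q$, so that $\delta S^q_t=S^{q+1}_t\delta$. On each $\tL$ we have the Hodge decomposition
$$
L^2(\tL,\E^q)=\ker\Box\oplus\overline{\ran\delta}\oplus\overline{\ran\delta^*},
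$$
where the first two summands make up $\ker\delta$. Denote the three projections by $P^q$, $R^q$ and $C^q$.

If $Q$ is any of these projections, or a sum of them, then $QS_t$ has a smooth kernel and
\begin{equation}\label{diag}
\tr(QS_t)(x,x)=\|QS_{t/2}(\cdot,x)\|^2 .
\end{equation}
The norm is the Hilbert--Schmidt norm of a map from $\E_x$ to $L^2(\tL,\E)$. We write $\phi(QS_t)$ for the integral of \eqref{diag} against $\mu$. By the spectral theorem,
\begin{equation}\label{int}
\tr(C^qS_t)(x,x)=\int_t^\infty\tr(\delta^*\delta S^q_s)(x,x)\,ds,\qquad
\tr(R^qS_t)(x,x)=\int_t^\infty\tr(\delta\delta^*S^q_s)(x,x)\,ds,
\end{equation}
with nonnegative integrands. In particular these functions are Borel. So is $\tr P^q(x,x)=\tr(P^qS_t)(x,x)$.

\begin{defn}
The Betti numbers of the complex are $b_q(\E)=\phi(P^q)$. For the Dolbeault complex of $E$ we denote them by $\dim_TH^q(E)$.
\end{defn}

\begin{lemma}\label{faithful}
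The number $b_q(\E)$ is finite. It is zero if and only if $P^q=0$ on the universal cover of almost every leaf.
\end{lemma}

\begin{proof}
We have $\tr P^q(x,x)\le\tr S^q_1(x,x)$, and the right hand side is bounded. Suppose $b_q(\E)=0$. By \eqref{mt} with $k(x,y)=\tr P^q(x,x)$, for almost every $x$ the continuous function $\tr P^q(y,y)$ vanishes on the whole cover of the leaf through $x$. There $P^q=0$. The converse is clear.
\end{proof}

\subsection{The vanishing of the correction term}
Differentiating $\sum_q(-1)^q\phi(S^q_t)$ in $t$ gives an alternating sum of differences
$$
\phi(\delta\delta^*S^{q+1}_t)-\phi(\delta^*\delta S^q_t).
$$
For a general quasi-invariant transverse measure there is no reason for these to vanish. We show that in our situation each of them does.

\begin{lemma}\label{bloch}
For all $q$ and all $s,t>0$ we have $\psi(S^q_s,S^q_t)=0$ and $\psi(S^q_s\Box,S^q_t)=0$.
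\end{lemma}

\begin{proof}
Fix $\tau>0$ and put $g(t)=\psi(S^q_{\tau-t},S^q_t)$ for $0<t<\tau$. Let $s,t>0$ with $s+t<\tau$, and apply Proposition \ref{psi}(ii) to $S^q_{\tau-s-t}$, $S^q_s$, $S^q_t$. The semigroup property gives
$$
g(t)-g(s+t)+g(s)=0.
$$
By (H2) the function $g$ is continuous, so it is linear. Proposition \ref{psi}(i) gives $g(\tau/2)=0$, and hence $g=0$. The second identity follows from the first by differentiation in $s$, which is permitted by (H2).
\end{proof}

\begin{thm}\label{susy}
For every holomorphic elliptic complex, every $q$ and every $t>0$,
$$
\phi(\delta^*\delta S^q_t)=\phi(\delta\delta^*S^{q+1}_t).
$$
\end{thm}

\begin{proof}
Write $S^q=S^q_{t/2}$ and put
$$
A_q=\psi(S^q\delta^*\delta,S^q),\qquad B_q=\psi(S^q\delta\delta^*,S^q).
$$
Lemma \ref{bloch} gives $A_q+B_q=0$. By the two identities of Proposition \ref{psi}(iv),
$$
A_q=\psi(S^q\delta^*,\delta S^q)=\psi(S^q\delta^*,S^{q+1}\delta)=\psi(\delta S^q\delta^*,S^{q+1})=B_{q+1}.
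$$
Since $B_0=0$, induction shows that $A_q=0$ for every $q$.

Now let $a=\delta S^q$. The first equality in the display above says that $\psi(a^*,a)=A_q=0$. Hence $\phi(a^*a)=\phi(aa^*)$ by Proposition \ref{psi}(iii). Finally, $a^*a=\delta^*\delta S^q_t$ and $aa^*=\delta\delta^*S^{q+1}_t$.
\end{proof}

\begin{cor}\label{ms}
For all $q$ and $t>0$ we have $\phi(C^qS_t)=\phi(R^{q+1}S_t)$. If $\alpha_q(t)\ge0$ denotes this common value, then
$$
\sum_{j\le q}(-1)^{q-j}\phi(S^j_t)=\sum_{j\le q}(-1)^{q-j}b_j(\E)+\alpha_q(t).
$$
In particular $\sum_q(-1)^qb_q(\E)=\sum_q(-1)^q\phi(S^q_t)$ for every $t>0$.
\end{cor}

\begin{proof}
The first statement follows from Theorem \ref{susy}, \eqref{int} and Tonelli's theorem. The Hodge decomposition then gives $\phi(S^j_t)=b_j(\E)+\alpha_j(t)+\alpha_{j-1}(t)$, and $\alpha_{-1}=\alpha_N=0$.
\end{proof}

\section{The mapping cone and invariance of the dimensions}

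A change of metric replaces $P^q$ by an equivalent projection. For a trace this settles the matter, but for our weight it gives no information. Instead we recover the two Betti numbers as the two sides of Corollary \ref{ms} for a degenerating family of acyclic complexes.

\subsection{A family of acyclic complexes}
Let $(\E,\delta)$ be a holomorphic elliptic complex. Let $\E'$ be the same complex with other fibre metrics, having bounded geometry in the same charts and frames. The two $L^2$ norms are equivalent, so the closure of $\delta$ is the same for both. We mark all objects associated with $\E'$ by a prime.

For $0\le\eps\le1$ define
$$
\mathcal F^q=\E^q\oplus\E'^{\,q-1},\qquad \delta_\eps(\xi,\eta)=(\delta\xi,\ \eps\xi-\delta\eta).
$$
Then $\delta_\eps^2=0$, and $\delta_\eps$ commutes with holomorphic functions. The operator $D_\eps=\delta_\eps+\delta_\eps^*$ is the sum of $D\oplus(-D')$ and $\eps$ times a fixed bounded operator of order zero. So $(\mathcal F,\delta_\eps)$ is a holomorphic elliptic complex, with constants independent of $\eps$. Let $S_{\eps,t}$ be its heat kernel, and note that $S_{0,t}=S_t\oplus S'_t$.

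For $\eps>0$, the kernel of $\delta_\eps$ in degree $q$ is
$$
K^q_\eps=\{(\delta\eta,\eps\eta):\ \eta\in\dom\delta\subset L^2(\tL,\E^{q-1})\}.
$$
This is also the range of $\delta_\eps$, since $(\delta\eta,\eps\eta)=\delta_\eps(\eta,0)$. Let $\Pi^q_\eps$ be the orthogonal projection onto $K^q_\eps$.

\begin{lemma}\label{limit}
On each $\tL$ the following hold as $\eps\downarrow0$.

\noindent (i) The projections $\Pi^q_\eps$ converge strongly to $R^q\oplus(P'^{\,q-1}+R'^{\,q-1})$.

\noindent (ii) For fixed $t$ and $x$ we have $S_{\eps,t}(\cdot,x)\to S_{0,t}(\cdot,x)$ in $L^2$. The $L^2$ norms are bounded uniformly in $\eps$, $x$ and the leaf.
\end{lemma}

\begin{proof}
(i) Regard $\delta$ as a closed operator from $L^2(\tL,\E'^{\,q-1})$ to $L^2(\tL,\E^q)$, and let $\delta^\dagger$ be its adjoint. Then $K^q_\eps$ is a graph, with orthogonal complement
$$
(K^q_\eps)^\perp=\{(\eps\zeta,-\delta^\dagger\zeta):\ \zeta\in\dom\delta^\dagger\}.
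$$
If $\eta\in\dom\delta$ and $\delta\eta_0=0$, then $(\delta\eta,\eta_0)$ is the limit of the vectors $(\delta\eta,\eps\eta+\eta_0)\in K^q_\eps$. Hence $\Pi^q_\eps\to1$ strongly on $\overline{\ran\delta}\oplus\ker\delta$. In the same way, if $\zeta\in\dom\delta^\dagger$ and $\delta^\dagger\zeta_0=0$, then $(\zeta_0,-\delta^\dagger\zeta)$ is the limit of the vectors $(\eps\zeta+\zeta_0,-\delta^\dagger\zeta)\in(K^q_\eps)^\perp$. Hence $\Pi^q_\eps\to0$ strongly on $\ker\delta^\dagger\oplus\overline{\ran\delta^\dagger}$. These two subspaces are orthogonal complements of one another, which proves (i).

(ii) Since $\|D_\eps-D_0\|=O(\eps)$, we have $e^{-tD_\eps^2}\to e^{-tD_0^2}$ in operator norm. The kernels satisfy (H2) uniformly in $\eps$. By the Arzel\`a--Ascoli theorem they therefore converge locally uniformly, and the Gaussian bound gives both assertions.
\end{proof}

\subsection{Comparison of the Betti numbers}

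\begin{thm}\label{invariance}
We have $b_q(\E)=b_q(\E')$ for every $q$.
\end{thm}

\begin{proof}
For $\eps>0$ the complex $(\mathcal F,\delta_\eps)$ has no harmonic sections. Its projections $R^q$ and $C^q$ are $\Pi^q_\eps$ and $1-\Pi^q_\eps$. So Corollary \ref{ms} and \eqref{diag} give
$$
\int_X\big\|(1-\Pi^q_\eps)S^q_{\eps,t/2}(\cdot,x)\big\|^2d\mu(x)
=\int_X\big\|\Pi^{q+1}_\eps S^{q+1}_{\eps,t/2}(\cdot,x)\big\|^2d\mu(x).
$$
By Lemma \ref{limit} and dominated convergence we may let $\eps$ tend to zero. The left hand side tends to
$$
\phi\big((P^q+C^q)S_t\big)+\phi\big(C'^{\,q-1}S'_t\big)=b_q(\E)+\alpha_q(t)+\alpha'_{q-1}(t),
$$
and the right hand side tends to
$$
\phi\big(R^{q+1}S_t\big)+\phi\big((P'^{\,q}+R'^{\,q})S'_t\big)=\alpha_q(t)+b_q(\E')+\alpha'_{q-1}(t).
$$
Here we have used Corollary \ref{ms} for $\E$ and for $\E'$. All the terms are finite, so the result follows.
\end{proof}

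\begin{proof}[Proof of Theorem \ref{A}]
In view of Lemma \ref{faithful}, only the independence of the metrics remains to be proved. Take a second pair of metrics on the leaves and on $E$, with volume form $\vol'=v\vol$. Let $\E'$ be the Dolbeault complex whose fibre metrics are $v$ times those induced by the second pair. With respect to $\vol$, the complex $\E'$ has the $L^2$ inner products defined by the second pair, and hence the same harmonic projections. The kernel of an operator with respect to $\vol$ is its kernel with respect to $\vol'$ multiplied by $v(y)$. So $b_q(\E')$ is the number $\dim_TH^q(E)$ computed from the second pair. Now apply Theorem \ref{invariance}.
\end{proof}

{\bf Remark}. For noncompact $X$ the same proof compares any two choices of metrics which have bounded geometry in the same charts and frames. The results of the next Section, except Proposition \ref{converse}, also hold under the standing assumptions of Section 2.

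\section{Local formulas}

\subsection{The Riemann--Roch theorem}

\begin{proof}[Proof of Theorem \ref{B}]
By Corollary \ref{ms}, for every $t>0$,
$$
\sum_q(-1)^q\dim_TH^q(E)=\int_X\sum_q(-1)^q\tr S^q_t(x,x)\,d\mu(x).
$$
On a K\"ahler manifold the local index theorem \cite{Pa}, \cite[Chapter 4]{BGV} states that
$$
\lim_{t\to0}\sum_q(-1)^q\tr S^q_t(x,x)\,\vol=\big[\Td(TL)\ch(E)\big]^{(n,n)}_x .
$$
The remainder in the heat expansion at $x$ is controlled by the geometry of a ball of fixed radius about $x$, so bounded geometry makes the convergence uniform \cite{Roe}. Since $\mu$ is finite, we can pass to the limit under the integral.
\end{proof}

The next Proposition shows that the class of currents cannot be enlarged. Let $X$ be compact. By a positive directed current we mean any functional $u\vol\mapsto\int u\,d\mu$ with $\mu$ a finite positive measure.

\begin{prop}\label{converse}
Let $T$ be a positive directed current and $E$ the trivial line bundle. If $\la T,\Td(TL)\ch(E)\ra$ is independent of the metric on $E$, then $\partial\db T=0$.
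\end{prop}

\begin{proof}
For the metric $e^{-u}$ we have $c_1(E)=\frac i{2\pi}\partial\db u$. The pairing is a polynomial in $u$, and its part of degree $n$ is a nonzero multiple of $\la T,(i\partial\db u)^n\ra$. This must vanish. By polarisation,
$$
\la T,\,i\partial\db u_1\wedge\dots\wedge i\partial\db u_n\ra=0
$$
for all leafwise smooth $u_1,\dots,u_n$. Take $u_1$ supported in a flow box. For $j\ge2$ take $u_j=|\ell_j(w)|^2$ near the support of $u_1$, with $\ell_j$ linear. The products $\bigwedge_{j\ge2}i\,d\ell_j\wedge d\bar\ell_j$ span the constant forms of bidegree $(n-1,n-1)$. Therefore $T$ annihilates $\partial\db\omega$ for every $(n-1,n-1)$-form $\omega$ supported in a flow box.
\end{proof}

\subsection{Morse inequalities}
In this subsection the leaves need not be K\"ahler. Let $E$ be a Hermitian holomorphic line bundle. Denote by $X(q)$ the set where its curvature is nondegenerate with exactly $q$ negative eigenvalues, and put $X(\le q)=\bigcup_{j\le q}X(j)$. The following extends Demailly's inequalities \cite{De}.

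\begin{thm}\label{morse}
For $0\le q\le n$,
$$
\limsup_{k\to\infty}\,k^{-n}\sum_{j\le q}(-1)^{q-j}\dim_TH^j(E^k)\le\frac{(-1)^q}{n!}\big\la T,\,1_{X(\le q)}\,c_1(E)^n\big\ra .
$$
In particular, if $\la T,1_{X(\le1)}c_1(E)^n\ra>0$, then $\dim_TH^0(E^k)$ grows at least like a positive multiple of $k^n$.
\end{thm}

\begin{proof}
Let $S^{j,k}_t$ be the heat kernel for $E^k$ in degree $j$. We use Bismut's local theorem \cite{Bi}, \cite[Sections 1.6 and 1.7]{MM}. For fixed $u>0$, the functions $k^{-n}\tr S^{j,k}_{u/k}(x,x)$ converge as $k\to\infty$ to functions $m_j(u,x)$ which depend only on the curvature eigenvalues at $x$. These are bounded uniformly for $u\ge1$, and pointwise
$$
\lim_{u\to\infty}m_j(u,\cdot)\vol=\frac{(-1)^j}{n!}1_{X(j)}\,c_1(E)^n .
$$
The proof of that theorem localises to a ball of fixed radius, so under bounded geometry the convergence in $k$ is uniform in $x$. By Corollary \ref{ms} with $t=u/k$, the upper limit in the statement is at most $\sum_{j\le q}(-1)^{q-j}\int m_j(u,x)\,d\mu(x)$. Now let $u\to\infty$. The last assertion is the case $q=1$.
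\end{proof}

\subsection{Riemann surface laminations}
Suppose now that $n=1$. A function on a Riemann surface is pluriharmonic if and only if it is harmonic, so harmonic currents are the same as harmonic measures. For compact $X$ they exist by \cite{Ga,Ca2}. The extremal ones are ergodic, because the restriction of a harmonic current to a Borel union of leaves is again harmonic.

To pass from the index to the individual dimensions we use a vanishing result. The integration by parts in its proof goes back to Yau \cite{Ya}.

\begin{lemma}\label{vanish}
Let $Y$ be a simply connected Riemann surface with a complete conformal metric, and let $E$ be a Hermitian holomorphic line bundle on $Y$. Then $E$ cannot have both a nonzero $L^2$ holomorphic section and a nonzero $L^2$ harmonic $(0,1)$-form.
\end{lemma}

\begin{proof}
The Hodge star identifies the harmonic $(0,1)$-forms antilinearly with the $L^2$ holomorphic sections of $K_Y\otimes E^*$. If both spaces were nonzero, the product of two nonzero elements would be a nonzero holomorphic one-form with integrable norm. Its real part is $du$ for a nonconstant harmonic function $u$, and $|du|\in L^1$. Choose compactly supported cutoff functions $\kappa_j\uparrow1$ with $|d\kappa_j|\le1/j$. Then
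$$
\int_Y\kappa_j\frac{|du|^2}{1+u^2}=-\int_Y\arctan(u)\,\la du,d\kappa_j\ra\longrightarrow0 .
$$
So $du=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The first formula is Theorem \ref{B}, since $\Td(TL)=1+\frac12c_1(TL)$. Let $T$ be ergodic and $E$ a line bundle. The leaves on whose universal cover $P^0\ne0$ form a measurable set, as do those on whose universal cover $P^1\ne0$. The two sets are disjoint by Lemma \ref{vanish}, so one of them is null. Hence one of the two dimensions is zero, and the second formula follows from the first. The last statement follows from Lemma \ref{faithful} and ergodicity.
\end{proof}

\section{Examples}

{\bf Example 1: the boundary action of a surface group}. Let $\Gamma$ be a torsion free cocompact Fuchsian group acting on the disc $\mathbb D$, and let $X=(\mathbb D\times S^1)/\Gamma$, with leaves the images of the sets $\mathbb D\times\{\xi\}$. This is the weak stable foliation of the geodesic flow. The Poisson kernel $h(w,\xi)$ and Lebesgue measure on $S^1$ define an ergodic harmonic current $T$. The von Neumann algebra is the hyperfinite factor of type III$_1$, see \cite[Chapter I]{C2}. We use the metric of curvature $-1$ and normalise $\mu(X)=1$, so that $\chi(T)=-1/2\pi$.

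For $s\in\R$, let $E_s$ be the trivial Hermitian line bundle with the holomorphic structure
$$
\db_s=\db-\tfrac s2\,\theta^{0,1},\qquad\theta=d\log h .
$$
None of these operators commutes with the modular group, because $h^{it}\db_sh^{-it}=\db_s-it\theta^{0,1}$. The function $h^{s/2}$ is a holomorphic frame, and the Laplacian of $\log h$ is $-1$. So $\deg_TE_s=s/4\pi$, and Theorem \ref{C} gives
$$
\dim_TH^0(E_s)-\dim_TH^1(E_s)=\frac{s-1}{4\pi},\qquad \dim_TH^0(E_s)=\frac{\max\{0,s-1\}}{4\pi}.
$$
For $s>1$ this agrees with the classical reproducing kernel of the weighted Bergman space. If the metric on $E_s$ is multiplied by an arbitrary positive smooth function on $X$, the Bergman density is in general no longer explicit, but by Theorem \ref{A} its mean is unchanged.

The operators $\db_s$ form a continuous family with a common symbol, while the index takes every real value. So the index depends on the holomorphic structure and does not factor through $K$-theory.

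Examples with leaves of higher dimension are obtained by pulling back this circle bundle along a nonconstant holomorphic map from a compact K\"ahler manifold to $\mathbb D/\Gamma$. The pull-back of the Poisson kernel is pluriharmonic.

{\bf Example 2: Gauss--Bonnet theorems}. Let $n=1$, let $T$ be ergodic, and take the trivial bundle $E=\OO$. A complete simply connected surface of bounded geometry has nonzero $L^2$ holomorphic functions only when it is the sphere. It has nonzero $L^2$ holomorphic one-forms only when it is conformally the disc. By Theorem \ref{C}, $\chi(T)$ is therefore positive, zero or negative according as almost every leaf is covered by the sphere, the plane or the disc. Thus the relation between curvature and conformal type found by Ghys and Candel \cite{Gh1,Ca1} is a consequence of an index theorem, just as it is for invariant transverse measures.

The argument extends to higher dimensions. Suppose that the leaves are K\"ahler and that, on the universal cover of almost every leaf, the K\"ahler form is the differential of a bounded one-form. By Gromov's theorem \cite{Gr}, the $L^2$ harmonic $(p,q)$-forms vanish for $p+q\ne n$. Apply Theorem \ref{B} to the bundles $\Omega^p$ of leafwise holomorphic $p$-forms. The component of bidegree $(n,n)$ of $\sum_p(-1)^p\ch(\Omega^p)\Td(TL)$ is $c_n(TL)$, so for every such harmonic current
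$$
(-1)^n\la T,c_n(TL)\ra=\sum_{p=0}^n\dim_TH^{n-p}(\Omega^p)\ge0 .
$$

{\bf Example 3: foliations of the projective plane}. Consider a holomorphic foliation of degree $m\ge2$ on $\mathbb{CP}^2$ whose singularities are hyperbolic and which has no invariant algebraic curve. These conditions hold generically. Let $X$ be the complement of the singular set.

We use the following known facts. There is a unique harmonic current $T$ with $\deg_T\OO(1)=1$; it is ergodic and is not closed \cite{FS}. The leaves are hyperbolic, their uniformising maps $\mathbb D\to\mathbb{CP}^2$ have uniformly bounded derivatives with respect to the Poincar\'e metric, and for this metric $\mu(X)<\infty$ \cite{DNS}. Moreover $\chi(T)=1-m$ by the formula for the Poincar\'e mass in \cite{Ng}.

By the bound on derivatives, a uniformising map sends each hyperbolic disc of a fixed small radius into a coordinate ball. Cauchy's estimates then show that $\OO(k)$, with the Fubini--Study metric, has bounded geometry. Our results therefore apply, and give
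$$
\dim_TH^0(\OO(k))=\max\Big\{0,\ k-\frac{m-1}2\Big\}.
$$
So $\OO(k)$ has nonzero holomorphic sections on the universal cover of $T$-almost every leaf, square integrable for the Poincar\'e area, exactly when $2k>m-1$.

\end{document}
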